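\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2cm,right=2cm,top=3cm,bottom=3.5cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{remark}{Remark}

\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\K{\mathcal{K}}
\def\N{\mathcal{N}}
\def\brho{\bar\rho}
\def\eps{\varepsilon}
\def\bG{\mathbf{G}}
\def\bt{\mathbf{t}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title{Exponentially long protection from collisions for planet-crossing orbits in mean motion resonance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the spatial $N$-body problem, planetary or restricted, near a mean motion resonance, and we allow the osculating ellipses of the resonant bodies to cross. We prove that the resonance prevents collisions, and keeps the semimajor axes almost constant, for times exponentially long in a negative power of the mass parameter $\mu$. This holds for every initial condition in an open zone around the resonance. The resonant angles need not librate, and eccentricities and inclinations need not be small. When all the mean motions are commensurable we find the asymptotic width of the protected zone. It is an explicit multiple of $\sqrt{\mu\log(1/\mu)}$, and any larger multiple contains solutions that collide within time $\mu^{-1/2}$. For the elliptic restricted three-body problem the result needs no condition on the shape or orientation of the orbits. This extends Nekhoroshev's theorem on the semimajor axes to resonant crossing orbits, and proves for the true equations of motion the protection mechanism found in the normal form by (Mar\`o and Gronchi 2018).
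\end{abstract}

\section{Introduction}

At perihelion Pluto is closer to the Sun than Neptune, but the two bodies do not approach each other, because their mean motions are in the ratio $2:3$ \cite{CH}. The same effect keeps many asteroids away from planets whose orbits they cross \cite{MB}. It is called the \emph{protection mechanism} of the resonance. The basic questions are which orbits are protected, and for how long.

Crossing orbits have mostly been studied through averaged equations. Gronchi and Milani \cite{GM} and Gronchi and Tardioli \cite{GT} continued the secular evolution beyond a crossing in the non-resonant case. Mar\`o and Gronchi \cite{MG} did so for the truncated resonant normal form. They also showed that, at a crossing with the resonant planet, the untruncated normal form diverges at the value of the resonant angle that allows a collision. This theory is used to compute proper elements \cite{FGS}. Its statements concern the averaged model, and its agreement with the true motion is tested numerically. Pousse and Alessi \cite{PA} gave rigorous finite time estimates for resonant averaging, valid as long as the solution stays outside the Hill sphere of the planet.

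For the true equations, stability of the semimajor axes over exponentially long times was proved by Nekhoroshev \cite{Nek} and Niederman \cite{Nie}; see also \cite{BN}. In these works the angular momentum keeps the ellipses apart, so that the perturbation is analytic in the whole accessible region. The stability results for crossing orbits that we know of are local around special motions, such as the Lagrange solutions or the horseshoe tori of \cite{NPR}. In the opposite direction, collision orbits of the planar circular problem become dense in an open set of crossing orbits as $\mu\to0$ \cite{GKZ}. Little is known analytically about the width of a resonance at high eccentricity \cite{Mal}, and in computations an empirical cutoff on the encounter distance is used \cite{Gal}.

We prove that a Nekhoroshev estimate holds even if the ellipses of some pairs of bodies can cross, provided that these pairs are resonant (Theorem~\ref{thm:main} and Corollary~\ref{cor:planets}). There is no exceptional set of initial conditions, and no assumption on the number or the transversality of the crossings. For a resonant chain we also prove that our protected zone has the largest possible width (Theorem~\ref{thm:sharp}). For example, take the spatial elliptic restricted three-body problem, with the planet at semimajor axis $1$. The half-width of the zone around a resonant semimajor axis $a^*$ is
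\begin{equation}\label{width}
\frac{|a-a^*|}{a^*}\sim\Delta(\mu):=\sqrt{\frac{8a^*}{3\,T\,U_*}\,\mu\log\frac1\mu}\,,
\end{equation}
where $T$ is the common period of the two bodies and $U_*$ is their largest possible encounter velocity (Theorem~\ref{thm:elliptic}).

The proof rests on an agreement of signs. The Keplerian Hamiltonian is concave in the actions, and the mutual potential is negative. Hence the resonant normal form, with its sign changed and its linear part removed, is a sum of a positive kinetic term and a potential that tends logarithmically to $+\infty$ at collision orbits. We show that this function is almost conserved on its sublevel sets, and we follow the estimates up to the level where averaging really breaks down.

Several tools come from elsewhere. Confinement by convexity near a periodic torus is Lochak's idea \cite{Loc}, and exponentially accurate averaging over one phase is due to Neishtadt \cite{Nei}. The relative sign of the twist and of an averaged interaction is used by Rom-Kedar and Turaev \cite{RT} to find stable choreographies near an elliptic periodic orbit. Truncated Magnus series appear as approximate integrals in \cite{KMS}, remainder estimates by a complex parameter in \cite{GV}, and families of periodic approximations in \cite{BF}. Here we measure the singular perturbation by its time integral instead of its maximum, which gives the sharp constant. We treat several fast frequencies by a convex combination of one-frequency integrals.

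The paper is organized as follows. Section~\ref{sec:eq} contains the equations and the normal form. In Section~\ref{sec:dist} we introduce the resonant distance and estimate the logarithmic barrier. The stability theorem is stated and proved in Section~\ref{sec:prot}, and the collision orbits are constructed in Section~\ref{sec:width}. Section~\ref{sec:ell} is devoted to the elliptic restricted problem. Three auxiliary results are collected in the Appendix.

\section{The equations and the resonant normal form}\label{sec:eq}

The gravitational constant and the mass of the Sun are set to $1$. The planets have masses $\mu m_i$, with $m_i>0$ fixed and $\mu$ small. We denote by $r_i\in\R^3$ the heliocentric positions, and set $x_{ij}=r_i-r_j$, $d_{ij}=|x_{ij}|$. We treat two problems together. Both have a Hamiltonian of the form
\begin{equation}\label{ham}
H=H_0+\mu H_1,\qquad H_1=R-\sum_{(i,j)}\frac{m_im_j}{d_{ij}}.
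\end{equation}

\medskip\noindent
{\bf (P)} \emph{The planetary problem.} There are $N$ planets, with barycentric momenta $\mu p_i$. The sum in \eqref{ham} is over all pairs $i<j$, and
\[
H_0=\sum_i\Bigl(\frac{|p_i|^2}{2m_i}-\frac{m_i}{|r_i|}\Bigr)=-\sum_i\frac{m_i^3}{2L_i^2},\qquad R=\frac12\Bigl|\sum_ip_i\Bigr|^2 .
\]
Here $L_i=m_i\sqrt{a_i}$, and $a_i$ is the osculating semimajor axis. All the bodies are called \emph{free}.

\medskip\noindent
{\bf (R)} \emph{The restricted problem.} The only free body is a massless asteroid, with index $1$, for which we set $m_1=1$. The planets $j=2,\dots,N$ move on given ellipses $r_j=r_j(\ell_j)$, with constant mean motions $\dot\ell_j=\omega_j$. Introducing actions $L_j$ conjugate to $\ell_j$, we have
\[
H_0=-\frac1{2L_1^2}+\sum_{j\ge2}\omega_jL_j,\qquad R=\sum_{j\geq2}m_j\frac{r_1\cdot r_j}{|r_j|^3},
\]
and the only pairs are $(1,j)$. The actions $L_j$, $j\geq2$, do not affect the motion, and compactness of a set will refer to the other variables. The ellipses may depend smoothly on $\mu$, as in the three-body problem, where $\omega_2^2a_2^3=1+\mu$. Our estimates are uniform with respect to this dependence, and geometric constants refer to $\mu=0$.

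\medskip
Let $\mathcal P$ be the set of points $z$ where the free bodies have non-rectilinear elliptic osculating orbits. The actions $L=(L_1,\dots,L_N)$ generate an analytic symplectic action $\Phi^\theta$, $\theta\in\T^N=\R^N/2\pi\Z^N$, on $\mathcal P$. It shifts the mean anomalies by $\theta$ and does not change the ellipses. We write $\nu(L)=\partial H_0/\partial L$ for the mean motions, and $a$ for the vector of the semimajor axes of the free bodies.

Fix $a=a^*$, with actions $L_i^*$ and mean motions $\omega\in\R^N$. We assume that for some $\gamma>0$, $\tau\geq0$
\begin{equation}\label{dioph}
|k\cdot\omega|\geq\gamma|k|^{-\tau}\quad\mbox{for all }k\in\Z^N\mbox{ with }k\cdot\omega\neq0,
\qquad\mbox{and we set}\quad b=\frac1{2(1+\tau)}.
\end{equation}
Exact resonances are allowed, and almost every vector of any resonant subspace satisfies \eqref{dioph} for a suitable $\tau$. If all the mean motions are commensurable we speak of a \emph{resonant chain}. Then $\tau=0$ and $b=1/2$.

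A pair $(i,j)$ is \emph{resonant} if $\omega_i/\omega_j$ is rational, the ratio $1$ included. In this case $T_{ij}$ is the least common multiple of the periods $2\pi/\omega_i$ and $2\pi/\omega_j$.

Let $E\subset\R^N$ be the smallest rational subspace containing $\omega$. Its image in $\T^N$ is the closure $\T_\omega$ of the line $t\omega$. We denote by $\av f(z)$ the average of $f(\Phi^\theta z)$ over $\theta\in\T_\omega$. The resonant normal form, with all the harmonics retained, is
\begin{equation}\label{nf}
H_0+\mu\av{H_1}=\mathrm{const}+\omega\cdot L-\mu W,
\qquad
W=\frac Q\mu+\sum_{(i,j)}m_im_j\Bigl\langle\frac1{d_{ij}}\Bigr\rangle-\av R,
\end{equation}
where
\begin{equation}\label{Q}
Q=\sum_{i\ \rm free}\Bigl[\frac{m_i^3}{2L_i^2}-\frac{m_i^3}{2L_i^{*2}}+\omega_i(L_i-L_i^*)\Bigr]
=\frac38\sum_{i\ \rm free}\frac{m_i}{a_i^*}\Bigl(\frac{a_i-a_i^*}{a_i^*}\Bigr)^2+O(|a-a^*|^3).
\end{equation}
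The function $Q$ is strictly convex in the free actions and vanishes at $a=a^*$. Thus the first two terms of $W$ are non-negative.

In the following $c,C$ denote positive constants, which may change from line to line. They never depend on $\mu$, on the parameter $M$ below, or on the solution.

\section{The resonant distance}\label{sec:dist}

We define the \emph{resonant distance}
\[
\rho(z)=\min_{(i,j)}\ \min_{\theta\in\T_\omega}d_{ij}(\Phi^\theta z).
\]
For a resonant pair the inner minimum is taken along a closed curve of $\T^2$. So $\rho$ is typically positive even when the two ellipses intersect.

A compact set $\K\subset\mathcal P$ is \emph{admissible} if it is invariant under all the maps $\Phi^\theta$, $\theta\in\T^N$, and the ellipses of each non-resonant pair are disjoint at every point of $\K$. Nothing is required of the resonant pairs.

A \emph{collision point} of a resonant pair $(i,j)$ is a point $z\in\mathcal P$ with $a=a^*$ and $d_{ij}=0$. If $U$ is the relative speed of the two Keplerian motions there, we set
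\begin{equation}\label{kappa}
\kappa(z)=\frac{2m_im_j}{T_{ij}\,U}\in(0,\infty].
\end{equation}
We denote by $\kappa_\K>0$ the minimum of \eqref{kappa} over all the resonant pairs and their collision points in $\K$, with $\kappa_\K=\infty$ if there are none.

\begin{lemma}\label{lem:barrier}
Let $\K$ be admissible and $0<\kappa'<\kappa_\K$. There exist $r_0,C>0$ such that
\[
\sum_{(i,j)}m_im_j\Bigl\langle\frac1{d_{ij}}\Bigr\rangle(z)\geq\kappa'\log\frac1{\rho(z)}-C
\qquad\mbox{for }z\in\K,\ |a-a^*|\leq r_0 .
\]
\end{lemma}

\begin{proof}
For a resonant pair let $\bar U=2m_im_j/(\kappa'T_{ij})$. This exceeds the relative speed at each of its collision points in $\K$. By compactness there is $r_0>0$ such that the derivative of $x_{ij}$ along the flow $\Phi^{t\omega}$ has norm at most $\bar U$ at the points of $\K$ with $|a-a^*|\leq r_0$ and $d_{ij}\leq r_0$.

We may assume that $\rho=\rho(z)<r_0/2$ and that $\rho$ is attained by a resonant pair, since otherwise $\rho$ is bounded below. Moving $z$ along the flow, we may also assume $d_{ij}(z)=\rho$. Then $d_{ij}(\Phi^{t\omega}z)\leq\rho+\bar U|t|$ for $|t|\leq t_0=\min\{r_0/(2\bar U),T_{ij}/2\}$. Therefore
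\[
m_im_j\Bigl\langle\frac1{d_{ij}}\Bigr\rangle\geq\frac{m_im_j}{T_{ij}}\int_{-t_0}^{t_0}\frac{dt}{\rho+\bar U|t|}=\kappa'\log\Bigl(1+\frac{\bar Ut_0}\rho\Bigr).\qedhere
\]
\end{proof}

\section{Dynamical protection from collisions}\label{sec:prot}

Our main result holds for both {\bf (P)} and {\bf (R)}.

\begin{theorem}\label{thm:main}
Assume \eqref{dioph}. Let $\K$ be admissible and $0<\kappa<\kappa_\K$. There exist $c,C>0$ with the following property. Let $M\geq1$ and $\mu>0$ satisfy
\[
\eta:=e^{M/\kappa}(M\mu)^b\leq c,
\]
and let $z(t)$ be any solution of \eqref{ham} with $z(0)\in\K$ and $W(z(0))\leq M$. Then, for $|t|\leq e^{c/\eta}$ and as long as $z(t)$ does not leave $\K$, the solution exists and
\begin{equation}\label{mainest}
d_{ij}(t)\geq c\,e^{-M/\kappa},\qquad
|a(t)-a^*|\leq C\sqrt{M\mu},\qquad
|W(z(t))-W(z(0))|\leq CM\eta .
\end{equation}
\end{theorem}

For fixed $M$ the mutual distances are bounded below independently of $\mu$, for $|t|\leq\exp(c\mu^{-b})$. The theorem also allows $M$ to grow like $\log(1/\mu)$. In the planetary problem the set $\K$ can be kept invariant by the total angular momentum $\bG=\sum_ir_i\times p_i$.

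\begin{cor}\label{cor:planets}
In problem {\bf (P)} assume \eqref{dioph} and let
\begin{equation}\label{amd}
G_0>\sum_iL_i^*-\min_iL_i^* .
\end{equation}
Suppose that the ellipses of non-resonant pairs cannot intersect when $a=a^*$ and $|\bG|\geq G_0$; this condition is empty for a resonant chain. Let $\kappa_*$ be the minimum of \eqref{kappa} over the collision points with $|\bG|\geq G_0$, and suppose it is finite. Fix $\rho_0>0$ and $0<\beta<\beta'<b$. For all small $\mu$, every solution with
\begin{equation}\label{zone}
|\bG|\geq G_0,\qquad\rho(z(0))\geq\rho_0,\qquad Q(z(0))\leq\beta\,\kappa_*\,\mu\log\frac1\mu
\end{equation}
exists for $|t|\leq\exp(\mu^{\beta'-b})$, and satisfies in this interval
\[
d_{ij}(t)\geq\mu^{\beta'},\qquad|a(t)-a^*|\leq C\sqrt{\mu\log(1/\mu)} .
\]
\end{cor}

\begin{remark}
Condition \eqref{amd} only serves to exclude rectilinear orbits. For two equal planets in the $3:2$ resonance, with planet $1$ inside, the ellipses can cross when the deficit $L_1^*+L_2^*-|\bG|$ exceeds $0.04\,L_1^*$. Condition \eqref{amd} allows any deficit smaller than $L_1^*$. The condition on $\rho$ removes only the initial phases that are close to a collision course. Their relative measure tends to $0$ with $\rho_0$.
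\end{remark}

Both statements follow from the next proposition.

\begin{prop}\label{prop:cons}
Let $\K$ be admissible and $A\geq1$. There exist $c,C>0$ with the following property. Let $M\geq1$, $0<\brho\leq1$, $\delta=\sqrt{M\mu}$ and $\eta=\delta^{2b}/\brho\leq c$. Suppose that for $0\leq t\leq t_1$, with $t_1\leq e^{c/\eta}$, a solution stays in
\[
\N=\bigl\{z\in\K:\ |a-a^*|\leq A\delta,\ \ \rho(z)\geq\brho/A,\ \ \av{1/d_{ij}}(z)\leq AM\mbox{ for all pairs}\bigr\}.
\]
Then $|W(z(t_1))-W(z(0))|\leq CM\eta$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $\kappa<\kappa'<\kappa_\K$, and set $M'=M\kappa'/\kappa$ and $\brho=e^{-M/\kappa}$. The two definitions of $\eta$ then agree. Let $z\in\K$ satisfy $W(z)\leq M'$. Since $R$ is bounded on $\K$, \eqref{nf} gives $Q\leq CM\mu$ and $\av{1/d_{ij}}\leq CM$. In particular $|a-a^*|\leq C\delta$, which is small. Lemma~\ref{lem:barrier} then gives $\kappa'\log(1/\rho)\leq M'+C$. Hence $\K\cap\{W\leq M'\}\subset\N$, for a constant $A$ independent of $M$ and $\mu$.

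The set $\N$ is compact and contains no collision, and $W$ is continuous near it. As long as the solution stays in $\K\cap\{W\leq M'\}$, Proposition~\ref{prop:cons} gives $W(z(t))\leq M+CM\eta$. This is less than $M'$ if $c$ is small, so the level $M'$ is never reached. The proposition is symmetric in the endpoints of the time interval, so negative times are covered too. This proves \eqref{mainest}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:planets}]
Let $\K=\{|a-a^*|\leq r_0,\ |\bG|\geq G_0\}$. For small $r_0$ we have $|r_i\times p_i|\geq G_0-\sum_{j\neq i}L_j\geq c$ on $\K$, by \eqref{amd}. So $\K$ is a compact subset of $\mathcal P$. It is admissible for small $r_0$, and $\kappa_\K=\kappa_*$.

Choose $\kappa<\kappa_*$ with $\beta\kappa_*/\kappa<\beta'$. By \eqref{zone} we can take $M=\beta\kappa_*\log(1/\mu)+C$, with $C$ depending on $\rho_0$. Then $e^{M/\kappa}=o(\mu^{-\beta'})$ and $\eta=o(\mu^{b-\beta'})$. The solution cannot leave $\K$, because $\bG$ is conserved and $|a-a^*|=o(1)$ by \eqref{mainest}.
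\end{proof}

\subsection{Proof of Proposition~\ref{prop:cons}}

Since $2b\leq1$ and $\eta$ is small, we have $\delta\leq\delta^{2b}=\eta\brho$. By Lemma~\ref{lem:periodic} in the Appendix, $\omega$ is a convex combination of finitely many vectors $v\in E$, each having a period $T\geq c$ with
\begin{equation}\label{vT}
Tv\in2\pi\Z^N,\qquad|v-\omega|\leq C\delta,\qquad T\delta\leq C\delta^{2b}=C\eta\brho .
\end{equation}
For a resonant chain one can simply take $v=\omega$. In the first three steps we fix one of these vectors.

\medskip\noindent\emph{Step 1: a periodic system.}
Write $z(t)=\Phi^{tv}w(t)$. Then $w$ solves Hamilton's equations for the $T$-periodic Hamiltonian
\[
K_t=H_v+\mu H_1\circ\Phi^{tv},\qquad H_v=H_0-v\cdot L,
\]
and $z(0)=w(0)$, $z(T)=w(T)$. Let $X_t$ be the vector field of $K_t$. Fix $z\in\N$ and consider, for $0<s\leq1$, the complex domains
\[
D_s=\{w:\ |w-z|<sc_0\brho,\ \ |L(w)-L(z)|<s\delta\},
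\]
where $c_0$ is a small constant and $L$ includes all the $N$ actions.

The functions $L$, $R\circ\Phi^\theta$ and $x_{ij}\circ\Phi^\theta$ extend holomorphically, with bounded derivatives, to a ball of fixed radius around $z$. This holds uniformly for $z\in\K$ and $\theta\in\T^N$. If $c_0$ is small, then for $w\in D_1$ and real $t$
\[
|x_{ij}(\Phi^{tv}w)-x_{ij}(\Phi^{tv}z)|\leq\frac{\brho}{4A}\leq\frac14d_{ij}(\Phi^{tv}z).
\]
Thus the principal branch of $(x_{ij}\cdot x_{ij})^{-1/2}\circ\Phi^{tv}$ is holomorphic on $D_1$. It is bounded by $C/d_{ij}(\Phi^{tv}z)$, and its gradient by $C/d_{ij}^2(\Phi^{tv}z)$. Setting $\lambda(t)=1+\sum_{(i,j)}1/d_{ij}(\Phi^{tv}z)$, we obtain on $D_1$
\begin{equation}\label{basic}
|\nabla H_v|\leq C\delta,\qquad|H_1\circ\Phi^{tv}|\leq C\lambda(t),\qquad|\nabla(H_1\circ\Phi^{tv})|\leq C\lambda(t)/\brho .
\end{equation}
For a resonant pair, $(v_i,v_j)$ is a non-zero multiple of $(\omega_i,\omega_j)$, because $v\in E$. So the mean of $1/d_{ij}(\Phi^{tv}z)$ over $[0,T]$ is exactly $\av{1/d_{ij}}(z)$. For the other pairs $1/d_{ij}$ is bounded on $\K$. Hence
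\begin{equation}\label{L1}
\mu\int_0^T\lambda(t)\,dt\leq C\mu MT=CT\delta^2 .
\end{equation}

\medskip\noindent\emph{Step 2: estimates of the Poisson brackets.}
Since $\{L,H_v\}=0$, \eqref{basic} and $\delta\leq\brho$ give
\[
\chi(t):=\sup_{D_1}\max\Bigl\{\frac{|X_t|}{c_0\brho},\frac{|\{L,K_t\}|}\delta\Bigr\}\leq C\Bigl(\frac\delta\brho+\frac{\mu\lambda(t)}{\delta\brho}\Bigr).
\]
By \eqref{vT} and \eqref{L1} there is a constant $C_1$ such that
\begin{equation}\label{eps}
\int_0^T\chi(t)\,dt\leq\eps:=C_1\eta .
\end{equation}
Let $s'<s$. With $t$ frozen, the flow of $X_t$ maps $D_{s'}$ into $D_s$ for complex times of modulus less than $(s-s')/\chi(t)$. Cauchy's inequality along this flow gives, for every holomorphic $f$,
\begin{equation}\label{cauchy}
\sup_{D_{s'}}|\{f,K_t\}|\leq\frac{\chi(t)}{s-s'}\sup_{D_s}|f| .
\end{equation}
We estimate the first bracket directly. In $\{K_t,K_{t'}\}$ the term $\{H_v,H_v\}$ vanishes, so \eqref{vT}, \eqref{basic} and \eqref{L1} give
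\begin{equation}\label{first}
\int_0^T\!\!\int_0^T\sup_{D_1}|\{K_t,K_{t'}\}|\,dt\,dt'\leq CT^2\Bigl(\frac{\delta^3}\brho+\frac{\delta^4}{\brho^2}\Bigr)\leq CT\delta^2\eta .
\end{equation}

\medskip\noindent\emph{Step 3: an approximate first integral.}
For $\zeta\in\mathbb C$ let $F_\zeta$ be the time-$T$ map of $\dot w=\zeta X_t(w)$. Thus $F_1$ is the time-$T$ map of \eqref{ham}. By Lemma~\ref{lem:magnus} the formal series $\sum_{n\geq1}\zeta^n\Omega_n$ is invariant under $F_\zeta$, where
\[
\Omega_1=\int_0^TK_t\,dt,\qquad
\Omega_n=\int_{[0,T]^n}c_n(t_1,\dots,t_n)\,\{\dots\{K_{t_1},K_{t_2}\},\dots,K_{t_n}\}\,dt_1\dots dt_n,
\]
and the $c_n$ are universal coefficients with $|c_n|\leq1$. These formulas define single-valued real functions near $\N$, which do not depend on the base point $z$. They also give the holomorphic extensions to $D_1$.

We use \eqref{first}, and then \eqref{cauchy} $n-2$ times with $s-s'=1/(2n)$. This gives
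\begin{equation}\label{Omn}
\sup_{D_{1/2}}|\Omega_n|\leq CT\delta^2\eta\,(2n\eps)^{n-2},\qquad n\geq2 .
\end{equation}
Moreover
\begin{equation}\label{Om1}
\sup_{D_1}|\Omega_1-\Omega_1(z)|\leq CT\delta^2 .
\end{equation}
Indeed $H_v$ is a function of $L$ with derivative $O(\delta)$, $L$ varies by less than $\delta$ on $D_1$, and the other term is bounded by \eqref{basic} and \eqref{L1}.

Let $n_*=\lfloor1/(8e\eps)\rfloor$ and $I_\zeta=\sum_{n=1}^{n_*}\zeta^n\Omega_n$. For $|\zeta|\leq e$, \eqref{eps} shows that the solution of $\dot w=\zeta X_t(w)$ starting at $z$ stays in $D_{1/2}$ up to time $T$. Therefore
\[
\zeta\mapsto I_\zeta(F_\zeta z)-I_\zeta(z)
\]
is holomorphic for $|\zeta|\leq e$. It is bounded by $CT\delta^2$, by \eqref{Omn}, \eqref{Om1} and $2en_*\eps\leq1/4$. By the formal invariance it has a zero of order greater than $n_*$ at $\zeta=0$. The Schwarz lemma and \eqref{Omn} give, for every $z\in\N$,
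\begin{equation}\label{I}
|I_1(F_1z)-I_1(z)|\leq CT\delta^2e^{-n_*},\qquad|I_1(z)-\Omega_1(z)|\leq CT\delta^2\eta .
\end{equation}

Now consider the given solution, and write $t_1=t'+jT$ with $0\leq t'<T$ and $j$ an integer. The function $\Omega_1$ is invariant under $\Phi^{tv}$. Using \eqref{first} with base point $z(0)$, we get
\[
|\Omega_1(z(t'))-\Omega_1(z(0))|=|\Omega_1(w(t'))-\Omega_1(w(0))|\leq\int_0^T\sup_{D_1}|\{\Omega_1,K_t\}|\,dt\leq CT\delta^2\eta .
\]
Next we apply \eqref{I} at the points $z(t'),z(t'+T),\dots,z(t_1)$, which all belong to $\N$. We have $j\leq Ce^{c/\eta}$ and $n_*\geq1/(C\eta)$, so $je^{-n_*}\leq C\eta$ if $c$ is small. Hence
\begin{equation}\label{oneperiod}
\frac1T|\Omega_1(z(t_1))-\Omega_1(z(0))|\leq C\delta^2\eta=C\mu M\eta .
\end{equation}

\medskip\noindent\emph{Step 4: combination of the periodic vectors.}
We have $\Omega_1/T=H_0-v\cdot L+\mu\av{H_1}_v$, where $\av\cdot_v$ is the mean along $\Phi^{tv}$. We saw in Step 1 that the resonant pairs contribute equally to $\av{H_1}_v$ and to $\av{H_1}$.

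The remaining part of $H_1(\Phi^\theta z)$ is a smooth function of $\theta\in\T^N$, with derivatives bounded uniformly on $\K$. Its two means differ by the sum of its Fourier coefficients with $k\cdot v=0$ and $k\cdot\omega\neq0$. For these $k$ we have $\gamma|k|^{-\tau}\leq|k\cdot(\omega-v)|\leq C|k|\delta$, that is $|k|\geq c\,\delta^{-2b}$. Therefore $|\av{H_1}_v-\av{H_1}|\leq C\delta^{2b}\leq C\eta$ on $\N$.

Finally, we combine the functions $\Omega_1/T$ of the different vectors $v$, with the convex weights that give $\omega$. By \eqref{nf} the result is
\[
H_0-\omega\cdot L+\mu\av{H_1}+O(\mu\eta)=\mathrm{const}-\mu W+O(\mu\eta).
\]
The proposition follows from \eqref{oneperiod}.\hfill$\square$

\section{The width of the protected zone}\label{sec:width}

The next result also holds for both {\bf (P)} and {\bf (R)}.

\begin{theorem}\label{thm:sharp}
Let $z_c$ be a collision point of a resonant pair, belonging to an admissible set, with $\kappa(z_c)<\infty$. For every $\eps>0$ there exists $\rho_0>0$ with the following property. For all small $\mu$ there is a solution in which this pair collides at a time $0<t\leq\mu^{-1/2}$, whose initial ellipses are $\eps$-close to those of $z_c$, and which satisfies
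\[
\rho(z(0))\geq\rho_0,\qquad Q(z(0))\leq\Bigl(\frac12+\eps\Bigr)\kappa(z_c)\,\mu\log\frac1\mu .
\]
\end{theorem}

For a resonant chain, Corollary~\ref{cor:planets} holds for every $\beta<1/2$. Apply Theorem~\ref{thm:sharp} at a point where $\kappa_*$ is attained. We see that for $\beta>1/2$ the zone \eqref{zone} contains collision orbits, after an arbitrarily small decrease of $G_0$ and for $\rho_0$ small enough. So the constant $1/2$ is sharp.

\subsection{Proof of Theorem~\ref{thm:sharp}}

Reversing time gives a problem of the same type, with the same $Q$, $\rho$ and $\kappa$. So it is enough to construct a solution that leaves a collision at $t=0$ and reaches the required set at a time $t\leq\mu^{-1/2}$. Let $(i,j)$ be the colliding pair, with $i$ free, and write $x=x_{ij}$, $T=T_{ij}$.

\medskip\noindent\emph{Choice of the collision.}
We first perturb $z_c$ slightly among the collision points. By rotating $p_i$ we make the two ellipses lie in different planes and have different parameters (semi-latus recta). The reciprocals of the two nodal distances of an ellipse add up to twice the reciprocal of its parameter. Hence the two ellipses now have only one common point. Their tangents there are independent, since neither is radial.

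Next we make the two ellipses of every pair distinct, so that they meet at finitely many points. We then shift the mean anomalies of the other bodies so that no other resonant pair collides along $\Phi^{t\omega}z_c$. This only requires avoiding finitely many hypersurfaces. After these changes, along $\Phi^{t\omega}z_c$ the distance $d_{ij}$ vanishes only for $t\in T\Z$, and the other distances are bounded below. We set $\kappa_c=\kappa(z_c)$, so that $2m_im_j/U=T\kappa_c$.

Near the torus $\{\Phi^\theta z_c\}$ we use smooth coordinates $(L,\ell,y)$ in which $\Phi^\theta$ is the translation of $\ell$. In this section $L$ contains only the free actions, and vectors added to $L$ are restricted to these components. If $d$ is the least mutual distance, then
\begin{equation}\label{eqs}
\dot L=-\mu\,\partial_\ell H_1,\qquad\dot\ell=\nu(L)+O(\mu/d^2),\qquad\dot y=O(\mu/d^2).
\end{equation}
Let $k\in\Z^N$ be a primitive vector with $k\cdot\omega=0$ and with non-zero entries only at $i,j$. Setting $\alpha=\sum_{l\ \rm free}3k_l^2\omega_l/L_l^*>0$, we have
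\begin{equation}\label{alpha}
k\cdot\nu(L^*-\xi k)=\alpha\xi+O(\xi^2),\qquad Q(L^*-\xi k)=\tfrac12\alpha\xi^2+O(\xi^3).
\end{equation}

Let $B$ be a large constant. By rescaling the momenta we find a point $z^0=(L^0,\ell^0,y^0)$ with $x=0$ and $L^0=L^*-B\sqrt\mu\,k$, which tends to $z_c$ as $\mu\to0$. Lemma~\ref{lem:eject} gives a solution that leaves a collision at $t=0$ and, at $t=T/2$, is within $C\sqrt\mu$ of the Keplerian motion starting at $z^0$. Here $C$ does not depend on $B$.

Let $(L_n,\ell_n,y_n)$ be the state of this solution at $t_n=(n-\frac12)T$, $n\geq1$. With the angles lifted to $\R^N$, we set
\[
\varphi_n=\ell_n+\tfrac12T\nu(L_n)-\ell^0-nT\omega,\qquad\sigma_n=k\cdot\varphi_n .
\]
Thus $\sigma_n$ is the resonant angle, measured from its collision value, predicted for the encounter at $t=nT$.

\begin{lemma}\label{lem:kick}
For each $A\geq1$ the following holds if $\vartheta>0$ is small, with constants depending on $A$ but not on $\vartheta$. Suppose that $\sigma=\sigma_n\in(0,1/2)$ and
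\begin{equation}\label{hyp}
\begin{gathered}
|\varphi_n|+|\nu(L_n)-\omega|\leq A\sigma,\qquad|L_n-L^0|+|y_n-y^0|+\mu/\sigma\leq\vartheta\sigma,\\
\sigma\log(1/\sigma)+|z^0-z_c|\leq\vartheta .
\end{gathered}
\end{equation}
Then on $[t_n,t_{n+1}]$ the solution stays within $C\mu/\sigma$ of the Keplerian motion with the same state at $t_n$, and
\begin{equation}\label{kick}
L_{n+1}-L_n=-\frac{T\kappa_c\,\mu}\sigma\bigl(k+O(\vartheta)\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $s=t-nT$, $\varphi=\varphi_n$, and let $\bt_l=\partial r_l/\partial\ell_l$ at $z^0$. Define the uniform motion
\[
\bar x(s)=(\varphi_i+\omega_is)\bt_i-(\varphi_j+\omega_js)\bt_j .
\]
The vectors $\bt_i,\bt_j$ are independent, $k\cdot(\varphi+\omega s)=\sigma$ and $|\varphi|\leq A\sigma$. Hence $|\bar x(s)|\geq c(\sigma+|s|)$.

As long as the solution is within $C_2\mu/\sigma$ of the Keplerian motion, \eqref{hyp} gives
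\begin{equation}\label{xbar}
x=\bar x(s)+O\bigl((\sigma+|s|)^2+(1+C_2)\vartheta\sigma\bigr).
\end{equation}
For small $\vartheta$ it follows that $|x|\geq\frac c2(\sigma+|s|)$ when $|s|\leq s_0$, where $s_0$ is a small constant. For the other values of $s$, and for the other pairs, the distances are bounded below, because the solution is close to $\Phi^{t\omega}z_c$. Therefore $\int\mu\,d^{-2}dt\leq C\mu/\sigma$, with $C$ independent of $C_2$ once $\vartheta$ is small. By \eqref{eqs} the first claim follows on choosing $C_2$ large.

To compute $L_{n+1}-L_n=-\mu\int\partial_\ell H_1\,dt$, we replace $\partial_\ell|x|^{-1}$ by $\partial_\varphi|\bar x|^{-1}$ for $|s|\leq s_0$. We have $\partial_\ell x=\partial_\varphi\bar x+O(\sigma+|s|)$. By \eqref{xbar} the error is at most
\[
C\int_{-s_0}^{s_0}\Bigl(\frac1{\sigma+|s|}+\frac{\vartheta\sigma}{(\sigma+|s|)^3}\Bigr)ds\leq C\Bigl(\log\frac1\sigma+\frac\vartheta\sigma\Bigr)\leq\frac{C\vartheta}\sigma .
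\]
The remaining terms of $\int\partial_\ell H_1\,dt$ are $O(1)$, and so is the error made by extending the integral to $s\in\R$.

The motion $\bar x$ has speed $U'=U+O(\vartheta)$. Its least distance $h$ from the origin is a multiple of $|k\cdot\varphi|$, with a factor independent of $\varphi$. Hence
\[
\int_\R\partial_\varphi\frac1{|\bar x|}\,ds=-\frac2{U'}\,\partial_\varphi\log h=-\frac2{U'}\frac k\sigma .
\]
Multiplying by $\mu m_im_j$ gives \eqref{kick}.
\end{proof}

\noindent\emph{Descent from the barrier.}
We choose the constants in the following order: $A$ as described below, $\vartheta$ small, $B$ large, $\sigma_*>0$ small, and finally $\mu$ small. Set $\sigma_0=0$ and
\[
\xi_1=B\sqrt\mu,\qquad\xi_{n+1}=\xi_n+T\kappa_c\,\mu/\sigma_n .
\]
We claim that, up to and including the first index with $\sigma_n>\sigma_*$,
\begin{equation}\label{ind}
L_n=L^*-\xi_n\bigl(k+O(\vartheta)\bigr),\qquad\sigma_n-\sigma_{n-1}=T\alpha\,\xi_n\bigl(1+O(\vartheta)\bigr).
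\end{equation}
For $n=1$ this follows from $L_1=L^0+O(\sqrt\mu)$, $\varphi_1=T(\nu(L^0)-\omega)+O(\sqrt\mu)$ and \eqref{alpha}.

Suppose that \eqref{ind} holds up to $n$, that Lemma~\ref{lem:kick} was applicable at the previous indices, and that $\sigma_n\leq\sigma_*$. Then for $m\leq n$ we have $\sigma_m\geq c\,mB\sqrt\mu$, and so $\mu/\sigma_m\leq C\sqrt\mu/(mB)$. In particular $n\leq C\sigma_*/(B\sqrt\mu)$ and $\xi_n=o(1)$. By the lemma, for $m<n$,
\begin{equation}\label{phi}
\varphi_{m+1}-\varphi_m=T\bigl(\nu(L_{m+1})-\omega\bigr)+O(\mu/\sigma_m),\qquad\mu/\sigma_m\leq C\xi_m/B^2 .
\end{equation}
Summing, we get $|\varphi_n|+|\nu(L_n)-\omega|\leq C(\xi_1+\dots+\xi_n)\leq A\sigma_n$. Here $A$ depends only on $z_c$, provided that the error terms in \eqref{ind} are less than $1/2$ and $B$ is large. This fixes $A$. Moreover
\[
|L_n-L^0|+|y_n-y^0|+\frac\mu{\sigma_n}\leq C\sqrt\mu+C\sum_{m\leq n}\frac\mu{\sigma_m}\leq C\sqrt\mu\,(1+\log n)\leq\frac CB\,\sigma_n .
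\]
So \eqref{hyp} holds at the index $n$. Now \eqref{kick} gives the first relation in \eqref{ind} for $n+1$, and \eqref{phi} with $m=n$ gives the second. The claim is proved.

For $n/2\leq m\leq n$ we have $\xi_{n+1}\leq\xi_m+C\sqrt\mu/B\leq2\xi_m$. Hence $\sigma_n\geq cn\xi_{n+1}$, and $(\sigma_{n+1}-\sigma_n)/\sigma_n\leq C/n$. By \eqref{ind},
\[
\xi_{n+1}^2-\xi_n^2=\frac{2\kappa_c\mu}\alpha\bigl(1+O(\vartheta)\bigr)\frac{\sigma_{n+1}-\sigma_n}{\sigma_n}
=\frac{2\kappa_c\mu}\alpha\bigl(1+O(\vartheta)\bigr)\Bigl(\log\frac{\sigma_{n+1}}{\sigma_n}+O(n^{-2})\Bigr).
\]
We sum up to the first index $n$ with $\sigma_n>\sigma_*$. There $\sigma_n=\sigma_*+o(1)$, so $\log(\sigma_n/\sigma_1)=(\frac12+o(1))\log(1/\mu)$. By \eqref{alpha} and \eqref{ind},
\[
Q(z(t_n))=\Bigl(\frac12+O(\vartheta)\Bigr)\kappa_c\,\mu\log\frac1\mu .
\]
Furthermore $t_n\leq\mu^{-1/2}$, and $(L_n,y_n)$ differs from its value at $z_c$ by $o(1)$. The lower bounds on the distances in the proof of Lemma~\ref{lem:kick} also apply along $\Phi^{t\omega}z(t_n)$, and give $\rho(z(t_n))\geq c\,\sigma_*=:\rho_0$. Taking $\vartheta$ small compared with $\eps$ completes the proof.\hfill$\square$

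\section{The elliptic restricted three-body problem}\label{sec:ell}

Consider {\bf (R)} with a single planet, with $m_2=1$, $\omega_2=1$ and any eccentricity $e'\in[0,1)$. Let $q'=1-e'$. We assume that $\omega_1=(a^*)^{-3/2}$ is rational and that $2a^*>q'$, which allows crossings. Let $T=T_{12}$. The largest encounter velocity occurs in a head-on collision at the perihelion of the planet:
\[
U_*=\sqrt{\frac2{q'}-1}+\sqrt{\frac2{q'}-\frac1{a^*}}\,.
\]
In this problem no first integral keeps the eccentricity of the asteroid away from $1$. We therefore continue the solutions through collisions with the Sun by the usual regularization. Recall that $\Delta(\mu)$ is defined in \eqref{width}.

\begin{theorem}\label{thm:elliptic}
Consider the solutions with
\begin{equation}\label{ellzone}
\rho(z(0))\geq\rho_0,\qquad|a(0)-a^*|\leq\lambda\,a^*\Delta(\mu).
\end{equation}
\begin{itemize}
\item[i)] Let $0<\lambda<1$, $\rho_0>0$ and $\lambda^2/2<\beta'<1/2$. For all small $\mu$, every such solution satisfies $d_{12}(t)\geq\mu^{\beta'}$ and $|a(t)-a^*|\leq C\Delta(\mu)$ for $|t|\leq\exp(\mu^{\beta'-1/2})$.
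\item[ii)] Let $\lambda>1$. There is $\rho_0>0$ such that, for all small $\mu$, one of these solutions collides with the planet within time $\mu^{-1/2}$.
\end{itemize}
\end{theorem}

\begin{proof}
Set $\kappa_*=2/(TU_*)$. By \eqref{Q}, the equality $|a-a^*|=\lambda a^*\Delta(\mu)$ corresponds to $Q=(\frac12\lambda^2+o(1))\kappa_*\mu\log(1/\mu)$. So ii) follows from Theorem~\ref{thm:sharp}, applied to the head-on collision.

To prove i), choose $L_2(0)$ so that $H=0$, and pass to the Kustaanheimo--Stiefel variables $(u,P)\in\R^8$ \cite{SS}. The motion takes place on the zero set of the bilinear first integral, where $|r_1|=|u|^2$ and $|p_1|^2=|P|^2/(4|u|^2)$. Up to a change of time, it is given by the zero level of the Hamiltonian
\[
J\sqrt{2L_2}-1+\mu|u|^2H_1,\qquad J=\frac{|P|^2/8+L_2|u|^2}{\sqrt{2L_2}} .
\]
We multiply it by $g=(1+J\sqrt{2L_2})/(2J^2)$ and set $\Gamma=g|u|^2$. This gives
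\begin{equation}\label{reg}
\tilde H=-\frac1{2J^2}+L_2+\mu\Bigl(\Gamma R-\frac\Gamma{d_{12}}\Bigr).
\end{equation}
On $\tilde H=0$ the new time $s$ satisfies $dt=\Gamma\,ds$.

The functions $J$ and $L_2$ are in involution. The flow of $J$ acts on $(u,P)$ as a harmonic oscillator of frequency $1/2$. It changes $\ell_2$ at the rate $\partial J/\partial L_2$, which has zero mean by the virial theorem. So $(J,L_2)$ generate an analytic torus action. After time $2\pi$ the flow of $J$ only changes the sign of $(u,P)$, and this does not affect any of our functions. Let $\K$ be the compact invariant set where the bilinear integral vanishes and
\[
|J-L_1^*|\leq r_0,\qquad|L_2-1/(2J^2)|\leq r_0 .
\]

The Hamiltonian \eqref{reg} has the form \eqref{ham}, with $J$ in place of $L_1$. The only difference is that the constant $m_1m_2$ is replaced by the analytic weight $\Gamma\geq0$, which is bounded below where $d_{12}$ is small. We check that the proof of Theorem~\ref{thm:main} still applies.
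\begin{itemize}
\item The proof of Proposition~\ref{prop:cons} is unchanged, with $v=\omega$ and period $2T$. The bounds \eqref{basic} hold with the weight, and Step 4 reduces to \eqref{nf}.
\item A bound on $W$ still bounds $\av{1/d_{12}}$, since $\av{1/d_{12}}\leq C(1+\av{\Gamma/d_{12}})$.
\item In Lemma~\ref{lem:barrier} we parametrize the flow $\Phi^{s\omega}$ by $dt=\Gamma\,ds$, so that $\av{\Gamma/d_{12}}=T^{-1}\int dt/d_{12}$. For $J=L_1^*$ and $L_2=1/(2J^2)$ this is the resonant Keplerian motion, whose speed at a collision is at most $U_*$. So the lemma holds for any $\kappa'<\kappa_*$, if $r_0$ is small.
\end{itemize}
Hence Theorem~\ref{thm:main} holds for \eqref{reg} in the time $s$, with $b=1/2$ and any given $\kappa<\kappa_*$, for $r_0$ small.

From $H=\tilde H=0$ we get
\begin{equation}\label{aJ}
L_2=\frac1{2J^2}+O(\mu/d_{12})=\frac1{2a}+O(\mu/d_{12}).
\end{equation}
In particular $J(0)=\sqrt{a(0)}+O(\mu)$. The resonant distance of the initial point for \eqref{reg} is at least $\rho_0/2$ for small $\mu$. Indeed, along any convergent sequence of initial points with $\mu\to0$, the curves that define the two resonant distances converge to the same regularized Keplerian motion. So we can take $M=(\frac12\lambda^2+o(1))\kappa_*\log(1/\mu)$ and argue as in Corollary~\ref{cor:planets}. By \eqref{mainest} and \eqref{aJ} the solution does not leave $\K$, and the estimates on $d_{12}$ and $a$ hold for $|s|\leq e^{c/\eta}$, where $\eta=o(\mu^{1/2-\beta'})$.

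It remains to return to the physical time, which is $\ell_2$ up to a constant. By Step 3, during each $s$-interval of length $2T$ the solution stays within $C\brho$ of an orbit of $\Phi^{s\omega}$. Along such an orbit $\ell_2$ increases by $2T$. Since $\brho\to0$, we get $|t|\geq c|s|-C$, and i) follows.
\end{proof}

\begin{remark}
If $e'=0$, the Jacobi integral and \eqref{mainest} keep the vertical angular momentum $Z$ of the asteroid almost constant. For orbits with $Z$ near a value $Z_0\neq0$ we can therefore apply Theorem~\ref{thm:main} to $\K=\{|a-a^*|\leq r_0,\ |Z-Z_0|\leq r_0\}$. When these orbits can cross the orbit of the planet, $U_*$ is replaced in \eqref{width} by \"Opik's encounter velocity $\sqrt{3-1/a^*-2Z_0}$, if the latter is positive.
\end{remark}

\section{Conclusions}

We proved that a mean motion resonance protects crossing orbits from collisions for exponentially long times, in the true equations of motion. The protection holds on whole sublevel sets of the function $W$, so it does not depend on the secular evolution or on transitions between libration and circulation. For resonant chains, and in particular for the three-body problem, the width of the protected zone is determined asymptotically. It exceeds the usual order $\sqrt\mu$ by a factor $\sqrt{\log(1/\mu)}$. The reason is that the barrier $\kappa\log(1/\rho)$ is effective down to $\rho\approx\sqrt\mu$, well inside the Hill sphere.

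The results have the following limits. They are asymptotic in $\mu$, and we did not evaluate the constants for the solar system. Crossings between non-resonant bodies are excluded; there the averaged potential is generically finite \cite{GT}, and there is no barrier. In problem {\bf (R)} the ellipses of the planets are fixed, while in \cite{MG} they precess; precession is included only in the full problem {\bf (P)}. Finally, with more than one independent fast frequency, we have not closed the gap between the constant $b$ of Corollary~\ref{cor:planets} and the constant $1/2$ of Theorem~\ref{thm:sharp}.

\appendix
\section{Appendix}

\begin{lemma}\label{lem:periodic}
Assume \eqref{dioph} and let $q=\dim E$. For all small $\delta$ there are $v_0,\dots,v_q\in E$ and $T_0,\dots,T_q\geq c$ such that $\omega$ is in the convex hull of the $v_h$, and
\[
T_hv_h\in2\pi\Z^N,\qquad|v_h-\omega|\leq C\delta,\qquad T_h\delta\leq C\delta^{2b}.
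\]
\end{lemma}

\begin{proof}
Let $r=\delta^{2b}$ and $S=C_0r^{-\tau}$. We first recall the known fact (see \cite{BGW}) that, for $C_0$ large, the curve $t\omega$ with $S\leq t\leq2S$ meets every ball of radius $r$ in $\T_\omega$.

The characters $k$ of $\T_\omega$ are orthogonal projections on $E$ of integer vectors of comparable length. So $|k\cdot\omega|\geq c|k|^{-\tau}$ for $k\neq0$. The numbers $k\cdot\omega$ with $|k|\leq K$ are thus $cK^{-\tau}$-separated, and $\sum_{0<|k|\leq K}|k\cdot\omega|^{-2}\leq CK^{2\tau}$. Let $f\geq0$ be a rescaled bump function of mean $1$ supported in the ball, so that $|\hat f(k)|\leq C(1+r|k|)^{-2\tau-1}$. Let $\psi\geq0$ be smooth, supported in $[1,2]$, with integral $1$. Summing over dyadic shells, we obtain
\[
\Bigl|\int\psi(t)f(St\omega)\,dt-1\Bigr|\leq C\sum_{k\neq0}\frac{|\hat f(k)|}{|S\,k\cdot\omega|^2}\leq\frac{Cr^{-2\tau}}{S^2}<1 .
\]
The integral is therefore positive, which proves the fact.

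Fix the vertices $e_0,\dots,e_q$ of a simplex in $E$ that still contains $0$ when each vertex is moved by at most $1$. Choose $T_h\in[S,2S]$ and $e_h'\in E$, with $|e_h'-e_h|\leq1$, such that $T_h\omega-re_h'\in2\pi\Z^N$. Set $v_h=\omega-re_h'/T_h$. The estimates follow from $r^{1+\tau}=\delta$. If $\sum_h\lambda_he_h'=0$ with convex weights $\lambda_h$, then $\omega$ is the convex combination of the $v_h$ with weights proportional to $\lambda_hT_h$.
\end{proof}

We use the following explicit form of the Magnus expansion \cite{Str}. For a family of operators $A(t)$, $0\leq t\leq T$, the logarithm of the formal series
\begin{equation}\label{dyson}
1+\sum_{n\geq1}\zeta^n\int_{0<t_1<\dots<t_n<T}A(t_1)\cdots A(t_n)\,dt
\end{equation}
is
\[
\sum_{n\geq1}\zeta^n\sum_{\pi\in S_n}\frac{(-1)^{e(\pi)}}{n^2\binom{n-1}{e(\pi)}}\int_{0<t_1<\dots<t_n<T}[\dots[A(t_{\pi(1)}),A(t_{\pi(2)})],\dots,A(t_{\pi(n)})]\,dt,
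\]
where $e(\pi)$ is the number of indices $l$ with $\pi(l)>\pi(l+1)$.

\begin{lemma}\label{lem:magnus}
Let $K_t$ be analytic in $w$ and continuous in $t$, and let $F_\zeta$ be the time-$T$ map of $\zeta K_t$. There are coefficients $c_n$, depending only on the order of $t_1,\dots,t_n$ and with $|c_n|\leq1$, such that the series $\Omega=\sum_n\zeta^n\Omega_n$ of Step 3 satisfies $\Omega\circ F_\zeta=\Omega$ as a formal series in $\zeta$.
\end{lemma}

\begin{proof}
Take $A(t)f=\{f,K_t\}$. The Taylor series in $\zeta$ of $f\circ F_\zeta$ is \eqref{dyson} applied to $f$. By the Jacobi identity, the commutator of $\{\cdot,f\}$ and $\{\cdot,g\}$ is $-\{\cdot,\{f,g\}\}$. So the logarithm of \eqref{dyson} is $\{\cdot,\Omega\}$, with $\Omega$ of the stated form. Since $\{\Omega,\Omega\}=0$, we get $\Omega\circ F_\zeta=\exp(\{\cdot,\Omega\})\Omega=\Omega$.
\end{proof}

\begin{lemma}\label{lem:eject}
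Let $z_c$ be chosen as in the proof of Theorem~\ref{thm:sharp}, and let $z^0$ be a point with $x=0$ in a small fixed neighborhood of $z_c$. For small $\mu$ there is a solution on $(0,T/2]$ with $x(t)\to0$ as $t\to0$, whose state at $T/2$ is within $C\sqrt\mu$ of the Keplerian motion starting at $z^0$.
\end{lemma}

\begin{proof}
Near $z^0$ we use coordinates $(x,\dot x,Y)$. In {\bf (P)}, $Y$ consists of $m_ir_i+m_jr_j$, $p_i+p_j$ and the variables of the other bodies. In {\bf (R)}, it consists of the anomalies of the planets. The equations take the form
\[
\ddot x=-\mu m\frac x{|x|^3}+f,\qquad|f|+|\dot Y|\leq C,
\]
with $m=m_i+m_j$ in {\bf (P)} and $m=m_j$ in {\bf (R)}.

Write $z^0=(0,Ue,Y^0)$ with $|e|=1$. For $0<r<\mu$ consider the solution with
\[
x(0)=re,\qquad\dot x(0)=\sqrt{U^2+2\mu m/r}\;e,\qquad Y(0)=Y^0 .
\]
The energy $\mathcal E=|\dot x|^2/2-\mu m/|x|$ satisfies $\mathcal E(0)=U^2/2$ and $\dot{\mathcal E}=f\cdot\dot x$. As long as $x$, $Y-Y^0$ and $\mathcal E-U^2/2$ are small, we have
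\[
\frac{d^2}{dt^2}\frac{|x|^2}2=2\mathcal E+\frac{\mu m}{|x|}+f\cdot x\geq\frac{U^2}2 .
\]
So $|x|$ increases, $|x|\geq Ut/2$ and $|\dot x|\leq C(1+\sqrt{\mu/t})$. Integrating, we find
\[
|x|-r+|\mathcal E-U^2/2|+|Y-Y^0|\leq C(t+\sqrt{\mu t}).
\]
Hence these estimates persist on a fixed interval $[0,t_*]$.

Moreover $|x\times\dot x|\leq\int_0^t|x||f|\leq Ct|x(t)|$. So the component of $\dot x$ orthogonal to $x$ is $O(t)$, and $x/|x|=e+O(t)$. At $t=\sqrt\mu$ we have $|\dot x|^2=U^2+O(\sqrt\mu)$, and therefore $z(\sqrt\mu)=z^0+O(\sqrt\mu)$.

On $[\sqrt\mu,t_*]$ the true and the Keplerian vector fields differ by $O(\mu/t^2)$, whose integral is $O(\sqrt\mu)$. On $[t_*,T/2]$ they differ by $O(\mu)$, since the Keplerian motion is far from collisions there. Gronwall's inequality gives the estimate at $T/2$, uniformly in $r$.

Finally let $r\to0$ along a sequence for which the states at $T/2$ converge. By the bounds above the limit solution exists on $(0,T/2]$, and it satisfies $|x|\leq C(t+\sqrt{\mu t})$ near $t=0$.
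\end{proof}

\end{document}
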